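# The Schwarz genus and the Lusternik–Schnirelmann category of Euclidean configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $d,n\ge2$ we determine the Schwarz genus of the configuration space of $n$ points in $\mathbb R^d$ and the Lusternik–Schnirelmann category of the unordered configuration space. The first formula includes the Schwarz genus of the general polynomial equation of every degree. The second disproves a conjecture of Roth whenever $d\ge 3$ and $n$ is not a prime power. We also improve Karasev's lower bound for the category of configuration spaces of manifolds.

## 1. Introduction

Let $F(M,n)$ be the space of $n$-tuples of distinct points of $M$, and let $B(M,n)=F(M,n)/S_n$.

For a finite group $G$, the *genus* $g_G(X)$ of a free $G$-space $X$ is the least number of invariant open sets that cover $X$ and each admit a $G$-map to $G$. Thus $g_G(X)=\operatorname{secat}(X\to X/G)+1$.

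The category is normalized: $\operatorname{cat}X\le c$ if $X$ is covered by $c+1$ open sets that are contractible in $X$. The equivariant category of $F(M,n)$ used in [K] equals $\operatorname{cat}B(M,n)+1$.

Let $D_p(n)$ be the sum of the base-$p$ digits of $n$, and put
$$\delta(n)=\min_{p\ \mathrm{prime}}D_p(n).$$
For $n\ge2$, we have $\delta(n)=1$ exactly when $n$ is a prime power.

### Previous results

The best previously known general bounds are
$$(d-1)(n-\delta(n))\ \le\ g_{S_n}(F(\mathbb R^d,n))-1\ \le\ \operatorname{cat}B(\mathbb R^d,n)\ \le\ (d-1)(n-1).\tag{1}$$
The first inequality is Karasev's theorem [K, Theorem 9], which holds for every smooth $d$-manifold. It extends results of Vassiliev [V] for $d=2$ and of Roth [R] for the prime $2$. The last inequality is in [R]. For prime powers the two ends of (1) agree; see also Blagojević, Lück and Ziegler [BLZ, Theorem 8.4].

For other $n$, the following was known.

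* For $d=2$, the genus enters Smale's lower bound for the complexity of finding the roots of a polynomial [Sm]. De Concini, Procesi and Salvetti [DPS] proved that it is $5$ for $n=6$. Arone [A] proved that it is less than $n$ if $n$ is neither a prime power nor twice a prime power. The exact value remained open in general, and so did the strict inequality for $n=2p^j$ with $p$ odd.
* Roth proved $\operatorname{cat}B(\mathbb R^2,n)=n-1$. He conjectured that $\operatorname{cat}B(\mathbb R^d,n)=(d-1)(n-1)$ for all $d$ and $n$ [R, Conjecture 1.3].

### New results

**Theorem A.** *For all $d,n\ge2$,*
$$g_{S_n}(F(\mathbb R^d,n))=(d-1)(n-\delta(n))+1.$$

In particular, the covering of the space of monic complex polynomials of degree $n$ without multiple roots by their ordered roots has genus $n-\delta(n)+1$. This is $n-1$ for every $n=2p^j$ with $p$ an odd prime and $j\ge1$. It is $13$ for $n=15$. We make no claim about the exact value of Smale's algorithmic complexity, for which the genus gives a lower bound.

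**Theorem B.** *For all $d,n\ge2$,*
$$\operatorname{cat}B(\mathbb R^d,n)=(d-1)(n-\delta(n))+\delta(n)-1.$$

This equals $(d-1)(n-1)-(d-2)(\delta(n)-1)$. So in this range Roth's formula holds if and only if $d=2$ or $n$ is a prime power. For example, $\operatorname{cat}B(\mathbb R^3,6)=9$, whereas the conjectured value was $10$.

**Theorem C.** *Let $M$ be a connected smooth manifold without boundary, of dimension $d\ge2$, and let $n\ge2$. If the universal cover of $M$ is not a closed rational homology sphere, then*
$$\operatorname{cat}B(M,n)\ge(d-1)(n-\delta(n))+\delta(n)-1.$$
*In the remaining case the same inequality holds with $\delta(n)-1$ replaced by $\max(\delta(n)-3,0)$.*

The bound obtained in [K] is the first summand alone. The gain tends to infinity along a set of integers of density one. Indeed, for fixed $c$ and $p$, at most $(2+\log_p x)^c$ integers $n\le x$ have $D_p(n)\le c$. Hence at most $\sqrt x\,(2+\log_2x)^c+4^c\pi(x)=o(x)$ integers $n\le x$ have $\delta(n)\le c$.

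Section 6 answers a question from [K] about $p$-tori.

### Method

For Theorem A we construct equivariant maps one prime at a time and combine them by a transfer. The idea of killing an equivariant obstruction by transfers from Sylow subgroups is familiar from Özaydin's work [Ö]. Here there are obstructions in many degrees. We treat them simultaneously using the stable cohomotopy Euler class (compare [KW]). These tools are standard. The new observation is that they apply in exactly the range needed to meet the lower bound in (1).

The upper bound in Theorem B follows from Theorem A and an inequality of Dranishnikov [D]. The lower bounds combine the block configurations of [V, K] with the idea behind the mapping theorem for category [FL].

## 2. Results used

Throughout, $d\ge2$ and all groups are finite. Besides textbook algebraic topology, we use four facts.

**(F1)** The space $F(\mathbb R^d,n)$ is $(d-2)$-connected [FN]. It is $S_n$-homotopy equivalent to a finite simplicial complex $K_n$ of dimension $(d-1)(n-1)$ with a free simplicial $S_n$-action [BZ, §3].

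**(F2)** Let $q$ be a power of a prime $p$, and let $L_q$ be $\mathbb F_p$ with $S_q$ acting by $\operatorname{sign}^{d-1}$. Some class in $H^{(d-1)(q-1)}(BS_q;L_q)$ has nonzero pullback to $B(\mathbb R^d,q)$ under the classifying map [K, Lemma 6]. For $q=1$ this is trivial.

**(F3)** Let $E_mG$ be the join of $m+1$ copies of $G$. It is an $m$-dimensional, $(m-1)$-connected free $G$-complex. A paracompact free $G$-space $X$ satisfies $g_G(X)\le m+1$ if and only if there is a $G$-map $X\to E_mG$ [Sch].

**(F4)** Let $X$ be a free $G$-CW complex, and let $Y\to Z$ be a $G$-map that is $c$-connected as an ordinary map. The induced map of equivariant homotopy sets $[X,Y]^G\to[X,Z]^G$ is bijective if $\dim X<c$ and surjective if $\dim X\le c$. We also use equivariant cellular approximation and the equivariant Whitehead theorem. See [tD, Chapter II, §2].

## 3. The genus

### 3.1. A transfer lemma

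**Lemma 1.** *Let $m\ge1$. Let $X$ be a finite free $G$-CW complex with $\dim X\le2m-1$, and let $Y$ be an $(m-1)$-connected finite $G$-CW complex. Let $H_1,\dots,H_s$ be subgroups of $G$ whose indices have greatest common divisor $1$. If there is an $H_i$-map $f_i:X\to Y$ for every $i$, then there is a $G$-map $X\to Y$.*

*Proof.* Let $SY$ be the unreduced suspension of $Y$, with points $[y,t]$ for $0\le t\le1$. Its cone points $\mathbf 0$ and $\mathbf 1$ are fixed by $G$. Take $\mathbf 0$ as the base point.

Let $V=\mathbb R[G]\oplus\mathbb R^2$, with trivial action on $\mathbb R^2$. Let $S^V$ be its one-point compactification, based at $\infty$. For based $G$-spaces $A$ and $T$, the trivial summand makes the based $G$-homotopy classes of maps $A\wedge S^V\to T$ an abelian group. Consider the based $G$-map
$$e:X_+\wedge S^V\to SY\wedge S^V,\qquad e(x\wedge v)=\mathbf 1\wedge v.$$

*Step 1: transfer maps.* Choose $v_i\in V$ with stabilizer exactly $H_i$, for instance the sum of the elements of $H_i$. Take disjoint open balls of a common radius $\varepsilon$ about the points $gv_i$. Identify the ball about $gv_i$ with $V$ by
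$$gv_i+u\longmapsto u/(\varepsilon-|u|).$$
Collapsing the complement of the balls gives a based $G$-map
$$c_i:S^V\to(G/H_i)_+\wedge S^V,$$
where $G$ acts diagonally on the target. Let $\tau_i:S^V\to S^V$ be $c_i$ followed by the projection. Each identification of a ball with $V$ preserves orientation, so $\deg\tau_i=[G:H_i]$.

*Step 2: the map $e\circ(1\wedge\tau_i)$ is $G$-null-homotopic.* For $0\le t\le 1$ define
$$X_+\wedge(G/H_i)_+\wedge S^V\to SY\wedge S^V,\qquad x\wedge gH_i\wedge v\longmapsto[g f_i(g^{-1}x),t]\wedge v.$$
This is well defined because $f_i$ is $H_i$-equivariant, and it is a based $G$-homotopy. At $t=0$ it is constant. At $t=1$, its composite with $1\wedge c_i$ is $e\circ(1\wedge\tau_i)$.

*Step 3: the map $e$ is $G$-null-homotopic.* Choose integers $a_i$ with $\sum a_i[G:H_i]=1$. Let $\tau:S^V\to S^V$ be a based $G$-map representing $\sum a_i[\tau_i]$. By Step 2,
$$[e\circ(1\wedge\tau)]=\sum_i a_i\,[e\circ(1\wedge\tau_i)]=0.$$
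Since $\deg\tau=1$, the self-map $1\wedge\tau$ of $X_+\wedge S^V$ is an ordinary homotopy equivalence. Since $X$ is free, every nontrivial subgroup of $G$ fixes only the base point of $X_+\wedge S^V$. By the equivariant Whitehead theorem, $1\wedge\tau$ is a based $G$-homotopy equivalence. Hence $[e]=0$.

*Step 4: desuspension.* Taking adjoints in Step 3, the constant maps $\mathbf 0,\mathbf 1:X\to SY$ become $G$-homotopic after composition with
$$SY\to\operatorname{Map}_*(S^V,SY\wedge S^V).$$
Here $G$ acts on the mapping space by conjugation. The space $SY$ is $m$-connected, so this map is $(2m+1)$-connected by Freudenthal's theorem. By (F4), the two constant maps $X\to SY$ are already $G$-homotopic.

Such a homotopy is a $G$-map from $X$ to the space $P$ of paths in $SY$ from $\mathbf 0$ to $\mathbf 1$. Consider the $G$-map
$$Y\to P,\qquad y\longmapsto(t\mapsto[y,t]).$$
As an ordinary map it is equivalent to the suspension map $Y\to\Omega\Sigma Y$, so it is $(2m-1)$-connected. Since $\dim X\le2m-1$, (F4) gives a $G$-map $X\to Y$. ∎

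### 3.2. Proof of Theorem A

The lower bound is Karasev's inequality in (1). For the upper bound put
$$m=(d-1)(n-\delta(n)).$$
By (F1) and (F3), it suffices to find an $S_n$-map $K_n\to E_mS_n$. We check the hypotheses of Lemma 1.

*The dimension.* We claim that $2\delta(n)\le n$. For $n=2,3$ we have $\delta(n)=1$. For $n\ge4$ put $b=D_2(n)\ge\delta(n)$. If $b\le2$, then $2b\le n$. If $b\ge3$, then $2b\le2^b-1\le n$. This proves the claim, and therefore
$$\dim K_n=(d-1)(n-1)<(d-1)n\le2m.$$

*The subgroups.* For a prime $p\le n$, write the base-$p$ expansion of $n$ as
$$n=q_1+\dots+q_k,\qquad k=D_p(n),$$
where each $q_i$ is a power of $p$, possibly $1$. Put $H_p=S_{q_1}\times\dots\times S_{q_k}\subset S_n$. By Legendre's formula for the $p$-adic valuation,
$$v_p(|H_p|)=\sum_i\frac{q_i-1}{p-1}=\frac{n-D_p(n)}{p-1}=v_p(n!).$$
So $p$ does not divide $[S_n:H_p]$. No prime greater than $n$ divides any of these indices. Hence their greatest common divisor is $1$.

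*The maps.* Splitting a configuration into blocks of sizes $q_1,\dots,q_k$ gives the middle one of the $H_p$-maps
$$K_n\to F(\mathbb R^d,n)\to\prod_iF(\mathbb R^d,q_i)\to\prod_iK_{q_i}.$$
The other two come from (F1). The last space is a free $H_p$-CW complex of dimension $(d-1)(n-D_p(n))\le m$. Since $E_mS_n$ is $(m-1)$-connected, an $H_p$-map $\prod_iK_{q_i}\to E_mS_n$ can be constructed one orbit of cells at a time. Composing gives an $H_p$-map $K_n\to E_mS_n$.

Lemma 1 now gives the required $S_n$-map. ∎

## 4. The upper bound for the category

The next lemma is a version of Dranishnikov's inequality [D, Theorem 4.5]. We include a proof of the form we need.

**Lemma 2.** *Let $r\ge1$, and let $K$ be an $(r-1)$-connected finite simplicial complex of dimension $N$ with a free simplicial $G$-action. If $g_G(K)\le m+1$ and $m\le N$, then*
$$\operatorname{cat}(K/G)\le m+\left\lfloor\frac{N-m}{r}\right\rfloor.$$

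*Proof.* Put $E=E_mG$ and choose a $G$-map $\varphi:K\to E$. By cellular approximation, $(\mathrm{id},\varphi)$ is $G$-homotopic to a map $(h,\psi):K\to K\times E$ with image in the $N$-skeleton of the product cell structure.

For $z\in K$, take barycentric coordinates in the barycentric subdivision. Let $\lambda_i(z)$ be the sum of the coordinates at barycentres of simplices of dimensions $ir,\dots,ir+r-1$. The open set $\{\lambda_i>0\}$ deformation retracts onto the subcomplex spanned by these barycentres. That subcomplex has dimension at most $r-1$, so $\{\lambda_i>0\}$ is contractible in $K$.

Similarly, for $z\in E$ let $\mu_b(z)$ be the sum of the coordinates at barycentres of $b$-simplices, where $0\le b\le m$. The set $\{\mu_b>0\}$ is a disjoint union of open stars that $G$ permutes freely. It therefore admits a $G$-map to $G$.

Both $(\lambda_i)$ and $(\mu_b)$ are invariant partitions of unity. Define functions on $K/G$ by
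$$w_{ib}([x])=\lambda_i(h(x))\,\mu_b(\psi(x)).$$
If $w_{ib}([x])>0$, the open cell containing $(h(x),\psi(x))$ has dimension at least $ir+b$. Thus $ir+b\le N$. Since $b\le m$, this gives
$$i+b\le b+\left\lfloor\frac{N-b}r\right\rfloor\le m+\left\lfloor\frac{N-m}r\right\rfloor=:c.$$

Let $O_{ib}$ be the open set where $w_{ib}>0$ and $w_{ib}>w_{i'b'}$ for all other pairs with $i'+b'=i+b$. These sets cover $K/G$. Indeed, given $x$, take the least $i$ maximizing $\lambda_i(h(x))$ and the least $b$ maximizing $\mu_b(\psi(x))$. Any other pair with the same sum has $i'<i$ or $b'<b$, so its product is strictly smaller.

Each $O_{ib}$ is contractible in $K/G$. Its preimage in $K$ is mapped by $\psi$ into $\{\mu_b>0\}$, so the covering $\pi:K\to K/G$ has a section $s$ over $O_{ib}$. The inclusion of $O_{ib}$ is $\pi s\simeq\pi hs$, and $hs$ takes values in $\{\lambda_i>0\}$, which is contractible in $K$.

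Sets $O_{ib}$ with the same value of $i+b$ are disjoint, and $K/G$ is path connected. Hence the $c+1$ sets $\bigcup_{i+b=j}O_{ib}$, for $0\le j\le c$, cover $K/G$ and are contractible in it. ∎

Apply Lemma 2 to $K_n$ with $r=d-1$ and $N=(d-1)(n-1)$. By Theorem A we may take $m=(d-1)(n-\delta(n))$. Then $(N-m)/r=\delta(n)-1$, so
$$\operatorname{cat}B(\mathbb R^d,n)\le(d-1)(n-\delta(n))+\delta(n)-1.\tag{2}$$

## 5. The lower bounds for the category

Let $M$ be a connected smooth $d$-manifold without boundary, and fix an open chart $\mathbb R^d\subset M$. Call $M$ *exceptional* if its universal cover is a closed rational homology sphere. Fix a prime $p$. Cohomology has coefficients $\mathbb F_p$ unless stated otherwise.

For $a\ne b$, let $A_{ab}\in H^{d-1}(F(\mathbb R^d,n))$ be the pullback of the standard generator of $H^{d-1}(S^{d-1})$ under $x\mapsto(x_a-x_b)/|x_a-x_b|$.

### 5.1. Families that are null-homotopic in $F(M,n)$

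**Lemma 3.** *Let $Z$ be a connected manifold, and let $x:Z\to F(\mathbb R^d,n)$ be a map that is null-homotopic in $F(M,n)$. There are classes $\alpha_a,\beta_a\in H^{d-1}(Z)$ such that*
$$x^*A_{ab}=\alpha_a+\beta_b\qquad\text{for all }a\ne b.$$
*If $M$ is not exceptional, then $x^*A_{ab}=0$ for all $a\neq b$.*

For $M=\mathbb R^d$, which is all that Theorem B requires, the lemma is obvious.

*Proof.* Lift the chart to the universal cover of $M$, and lift the null-homotopy coordinate by coordinate. The lifted points remain distinct. The lifted homotopy ends at a constant map because $Z$ is connected. So we may assume that $M$ is simply connected, and hence oriented.

Let $u\in H^d(M^2,F(M,2))$ be the Thom class of the diagonal, and let $\Delta\in H^d(M^2)$ be its image. Choose the sign of $u$ so that its restriction to $((\mathbb R^d)^2,F(\mathbb R^d,2))$ is the coboundary of $A_{12}$.

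Write the unreduced suspension of $Z$ as a union of two cones, $SZ=C_+\cup_ZC_-$. Extend $x$ to a map
$$y=(y_1,\dots,y_n):SZ\to M^n,$$
using the linear contraction of $(\mathbb R^d)^n$ on $C_+$ and the given null-homotopy in $F(M,n)$ on $C_-$. Then $(y_a,y_b)$ maps $(SZ,C_-)$ to $(M^2,F(M,2))$. By naturality, the isomorphisms
$$H^d(SZ)\cong H^d(SZ,C_-)\cong H^d(C_+,Z)\cong H^{d-1}(Z)$$
take $(y_a,y_b)^*\Delta$ to $x^*A_{ab}$.

Choose a base point of $M$. The map $y_a$ is homotopic to one sending $C_+$ to the base point, and $y_b$ is homotopic to one sending $C_-$ to the base point. So $(y_a,y_b)$ is homotopic to a map into $M\vee M$. Let $\alpha,\beta\in H^d(M)$ be the restrictions of $\Delta$ to the two wedge summands. Then
$$(y_a,y_b)^*\Delta=y_a^*\alpha+y_b^*\beta,$$
which proves the first assertion.

If $M$ is noncompact, then $H^d(M)=0$. If $M$ is closed and is not a rational homology sphere, then $H^i(M;\mathbb F_p)\ne0$ for some $0<i<d$. By Poincaré duality, every class in $H^d(M)$ is then a product of two classes of positive degree, and such products vanish on a suspension. In both cases $y_a^*\alpha=y_b^*\beta=0$. ∎

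### 5.2. Proof of Theorem C

Choose $p$ with $D_p(n)=\delta(n)=:k$, and write $n=q_1+\dots+q_k$ with each $q_i$ a power of $p$. Put $m=(d-1)(n-k)\ge1$ and $H=\prod_iS_{q_i}$. Define
$$\widetilde Y=F(\mathbb R^d,k)\times\prod_{i=1}^kF(\mathbb R^d,q_i),\qquad Y=\widetilde Y/H=F(\mathbb R^d,k)\times\prod_{i=1}^kB(\mathbb R^d,q_i),$$
where $H$ acts trivially on the first factor.

*A map to the configuration space.* For $c\in F(\mathbb R^d,k)$ put $\rho(c)=\frac13\min_{i\ne l}|c_i-c_l|$, with $\rho=1$ if $k=1$. Define an $H$-map $j:\widetilde Y\to F(\mathbb R^d,n)$ by sending $(c,z^1,\dots,z^k)$ to the configuration whose $i$-th block consists of the points
$$c_i+\rho(c)\frac{z^i_a}{1+|z^i_a|},\qquad1\le a\le q_i.$$
It induces a map $f:Y\to B(M,n)$.

Let $\bar A_{il}\in H^{d-1}(Y)$ be the class $A_{il}$ pulled back from the first factor. If $a$ lies in block $i$ and $b$ lies in block $l\ne i$, then shrinking $\rho$ to zero shows that
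$$j^*A_{ab}\ \text{ is the pullback of }\bar A_{il}\text{ to }\widetilde Y.\tag{3}$$

*A nonzero product.* If $M$ is not exceptional, put $\ell=k-1$ and let $t_1,\dots,t_\ell$ be the classes
$$\bar A_{r1},\qquad 2\le r\le k.$$
Their product is nonzero on the first factor of $Y$. To see this, map $(S^{d-1})^{k-1}$ into $F(\mathbb R^d,k)$ by $c_1=0$ and $c_r=ru_r$, where $u_r\in S^{d-1}$. The classes pull back to the generators of the factors.

If $M$ is exceptional, put $\ell=\max(k-3,0)$ and let $t_1,\dots,t_\ell$ be the classes
$$\bar A_{r1}-\bar A_{r2}-\bar A_{31}+\bar A_{32},\qquad4\le r\le k.$$
Their product is again nonzero on the first factor. For $k\le3$ the product is empty and equals $1$. For $k\ge4$, take $c_1=0$, fix distinct points $c_2,c_3$ of norm greater than $k$, and put $c_r=ru_r$ for $r\ge4$. On this product of spheres the last three terms of each class vanish, and the first terms give the generators.

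By (F2) and the Künneth formula, there is a class in $H^m(BH;L)$, where $L=\bigotimes_iL_{q_i}$, with nonzero pullback to $\prod_iB(\mathbb R^d,q_i)$. Let $\xi\in H^m(Y;L)$ be its pullback to $Y$. The Künneth formula also gives
$$\xi\,t_1\cdots t_\ell\ne0.\tag{4}$$

*Restriction to categorical sets.* Let $U\subset B(M,n)$ be open and contractible in $B(M,n)$. We claim that $\widetilde Y\to Y$ has a section over $f^{-1}(U)$, and that every $t_i$ vanishes on $f^{-1}(U)$.

It suffices to treat one component $Z$ of $f^{-1}(U)$. Since $j$ is $H$-equivariant and $S_n$ acts freely on $F(M,n)$, the map $j$ identifies $\widetilde Y\to Y$ with a subcovering of the pullback of $F(M,n)\to B(M,n)$ along $f$. That pullback is trivial over $Z$, because $f|_Z$ is null-homotopic. Hence $\widetilde Y\to Y$ has a section $s$ over $Z$.

The map $x=js$ is a lift of $f|_Z$, so it is null-homotopic in $F(M,n)$. Choose an index $a_i$ in each block $i$. By (3) and Lemma 3,
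$$\bar A_{il}|_Z=x^*A_{a_ia_l}=\alpha_{a_i}+\beta_{a_l}.$$
In the nonexceptional case these classes are zero. In the exceptional case the four terms defining each $t_i$ cancel. This proves the claim.

*Conclusion.* Suppose that $\operatorname{cat}B(M,n)<m+\ell$. By the claim, $Y$ has an open cover $V_1,\dots,V_{m+\ell}$ such that over each member the covering $\widetilde Y\to Y$ has a section and all the $t_i$ vanish.

Put $W=V_1\cup\dots\cup V_m$. The part of $\widetilde Y$ over $W$ has $H$-genus at most $m$. By (F3), the classifying map $W\to BH$ factors up to homotopy through the $(m-1)$-dimensional complex $E_{m-1}H/H$. Therefore $\xi|_W=0$.

So $\xi$ lifts to $H^m(Y,W;L)$, and $t_i$ lifts to $H^{d-1}(Y,V_{m+i})$. The product of these lifts lies in $H^*(Y,Y;L)=0$, contradicting (4). Hence $\operatorname{cat}B(M,n)\ge m+\ell$. ∎

**Proof of Theorem B.** Combine (2) with Theorem C for $M=\mathbb R^d$. ∎

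## 6. The genus for $p$-tori

Let $G=(\mathbb Z/p)^k$, with $k\ge 1$, act on $F(\mathbb R^d,p^k)$ through its regular permutation action. Let $\gamma_G(X)$ be the least number of invariant open sets that cover $X$ and each admit a $G$-map to a discrete $G$-set without fixed points. This is the invariant $G$-gen of [K].

Karasev [K, Corollary 8] proved that
$$\gamma_G(F(\mathbb R^d,p^k))\ge(d-1)(p-1)p^{k-1}+1.$$
He asked whether the right side can be raised to $(d-1)(p^k-1)+1$, which is the upper bound given in [KV, Theorem 5.2]. The block-splitting map of §3.2 shows that the answer is no for $k\ge2$.

**Proposition 4.** $\gamma_G(F(\mathbb R^d,p^k))=(d-1)(p-1)p^{k-1}+1.$

*Proof.* Write $G=C\times Q$ with $|C|=p$. Splitting a configuration along the cosets of $C$ gives $G$-maps
$$F(\mathbb R^d,p^k)\to F(\mathbb R^d,p)^Q\to(K_p)^Q,$$
where $C$ acts diagonally and $Q$ permutes the factors. The target is a polytopal complex of dimension $N=(d-1)(p-1)p^{k-1}$ on which $C$ acts freely.

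For each $0\le i\le N$, consider the open stars of the barycentres of the $i$-cells in the barycentric subdivision. They are disjoint, and $G$ permutes them without fixing any of them. Their unions, one for each $i$, form a cover by $N+1$ sets of the required kind. Pulling this cover back gives the upper bound, which matches Karasev's lower bound. ∎
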